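\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\vf}{\mathsf V}
\newcommand{\on}{\,\llcorner\,}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

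\title{Bending energy of bilayers in a mesoscale membrane model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the thin-layer limit of the Peletier--R\"oger membrane energy, the sum of a perimeter and a Monge--Kantorovich distance, in three and more dimensions. Configurations with bounded excess energy converge along subsequences to integral varifolds with even multiplicity and square-integrable second fundamental form. Their energy is asymptotically bounded below by a Canham--Helfrich functional, and the bound is attained at every smooth closed embedded surface. This proves the compactness and lower bound conjectured by Lussardi, Peletier, and R\"oger. We also calculate the second variation of the flat bilayer of optimal width in Fourier modes. It controls the curvature of an auxiliary surface, but not that of the interface. The main step towards the limit is an analogous estimate that holds for arbitrary configurations.

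As an application we show that almost minimisers in a three-dimensional container converge to a round vesicle.
\\[2\jot]
\textbf{Keywords:} lipid bilayers, partial localisation, Canham--Helfrich energy, second variation, optimal transport, curvature varifolds, $\Gamma$-convergence\\[2\jot]
\textit{Mathematics Subject Classification (2020):} 49J45, 49Q20, 49Q22, 74K15
\end{abstract}

\section{Introduction}

\subsection{Membranes and curvature energies}

Lipid molecules in water assemble into sheets that are two molecules thick. The hydrophobic tails form the interior of the sheet and the hydrophilic heads cover its two faces. On large scales such a bilayer is described as a closed surface with an energy that is quadratic in the curvatures, following Canham and Helfrich~\cite{Canham,Helfrich}. That description presupposes the surface. On the molecular scale nothing forces the material to form a sheet, to keep a uniform thickness, or to avoid holes and edges.

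The goal of this paper is to derive both the surface and its curvature energy from a model in which neither is assumed.

\subsection{The mesoscale model}

The model is due to Peletier and R\"oger~\cite{PR}, and has its origin in~\cite{BlomPeletier}. Tails and heads occupy disjoint bounded sets $U,V\subset\R^n$, $n\ge2$, with densities $u=\e^{-1}\chi_U$ and $v=\e^{-1}\chi_V$ of the same fixed mass $M>0$. The energy is
\[
\cF_\e(U,V)=\Per(U)+\frac1\e\, d_1(u,v),
\]
where $d_1$ is the Monge--Kantorovich distance with cost $|x-y|$. The perimeter penalises contact of the tails with heads or water. The distance represents the bond between the head and the tail of a molecule. Existence of minimisers for energies of this type is studied in~\cite{CG,NTV}.

A flat bilayer, with a tail layer of width $2a\e$ between two head layers of width $a\e$, has energy-to-mass ratio $a+1/a$. The \emph{optimal width} corresponds to $a=1$, and bending appears in the rescaled excess energy
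\[
\cG_\e(U,V):=\frac{\cF_\e(U,V)-2M}{\e^2}.
\]

\subsection{From two to three dimensions}\label{sec:history}

For $n=2$ it is proved in~\cite{PR} that $\cG_\e$ converges to the elastica energy of a system of closed curves. For $n=3$, Lussardi, Peletier, and R\"oger~\cite{LPR} proved a lower estimate at fixed $\e$ in terms of the optimal transport rays. They identified the limit formally as
\begin{equation}\label{eq:helfrich}
2\int_\Sigma\Bigl(\frac14H^2-\frac16K\Bigr)\,d\mathcal H^2,
\end{equation}
where $H$ is the sum and $K$ the product of the principal curvatures, and they constructed recovery sequences. Compactness and the matching lower bound were left as a conjecture.

There are two obstacles. First, the estimate of~\cite{LPR} involves only an approximate derivative of the ray direction. It says nothing where the rays are short or absent, and it does not allow integration by parts. Second, the two faces of a bilayer cancel as oriented boundaries when $\e\to0$, so that the structure of the limit does not follow from compactness of sets of finite perimeter. Lussardi and R\"oger~\cite{LR} proved a lower bound for a reduced surface--director energy, in which the thickness is absent and a Lipschitz director is part of the data. As far as we know, this is the closest existing result, and the problem for $\cG_\e$ itself has remained open.

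\subsection{Stability of the flat bilayer}

Van Gennip and Peletier~\cite{vGP} analysed layers in a related model, with an $H^{-1}$-norm in place of $d_1$. They take the layer of optimal width, displace its interfaces, and split the second variation into Fourier modes, each of which is a small explicit quadratic form. They also observe that the long-wave behaviour of these forms reproduces the curvature energy. The next theorem applies their method to $\cF_\e$.

At unit thickness the excess energy is
\[
\cE(U,V):=\Per(U)+d_1(\chi_U,\chi_V)-2|U|.
\]
Let $\T_L$ be the circle of length $L$. For smooth functions $b$ (bending) and $q$ (thickness) on $\T_L^{n-1}$, put $p_\pm=q\pm b$ and
\[
U_\delta:=\{(x',x_n)\in\T_L^{n-1}\times\R:\ -1-\delta p_-(x')<x_n<1+\delta p_+(x')\}.
\]

\begin{theorem}\label{th:second}
As $\delta\to0$,
\[
\inf_V\cE(U_\delta,V)=\delta^2\sum_{k\in\frac{2\pi}L\Z^{n-1}}
\left[\frac{|k|^4}{2+|k|^2}\,|\hat b_k|^2+\frac{2-|k|^2+|k|^4}{1+|k|^2}\,|\hat q_k|^2\right]+O(\delta^3),
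\]
where the infimum is over bounded sets $V$ disjoint from $U_\delta$ with $|V|=|U_\delta|$.
\end{theorem}

All modes except the translation are therefore strictly stable. For $\cG_\e$ the symbol of the bending mode becomes $|k|^4/(2+\e^2|k|^2)$. For long waves this agrees with~\eqref{eq:helfrich}. For short waves it is only of second order, so the curvature of the interface is not controlled. The proof shows what is controlled instead. The quadratic form equals
\begin{equation}\label{eq:squares}
\sum_\pm\int_{\T_L^{n-1}}\Bigl[m_\pm^2+\frac12|\nabla(p_\pm-\tau_\pm)|^2+\frac14(\Delta\tau_\pm)^2\Bigr],
\end{equation}
where $m_\pm$ are the variations of the masses of the two leaflets, and $\tau_\pm$ describe auxiliary surfaces obtained by smoothing the interfaces on the scale of the thickness.

The analogue for general configurations is a vector field that is Lipschitz on the scale of the thickness, is close to the normal on the \emph{whole} interface, and has its derivative bounded by the energy. Proposition~\ref{prop:director} provides such a field with no smallness assumption. It is the nonlinear form of~\eqref{eq:squares}, and both results rest on the same expansion, Lemma~\ref{lem:ray}.

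\subsection{The limit of vanishing thickness}

For a symmetric matrix $A$ let
\[
Q(A):=\frac16(\tr A)^2+\frac1{12}|A|^2,\qquad |A|^2=\tr A^2.
\]
If $A$ is the shape operator of a surface in $\R^3$, then $Q(A)=\frac14H^2-\frac16K$. We write $\cV$ for the class of integral $(n-1)$-varifolds $\mu$ with even multiplicity and weak second fundamental form $A\in L^2$, and $\cW(\mu)=\int Q(A)\,d\mu$; see Definition~\ref{def:V}. The admissible set $\cK_\e$ is given in Definition~\ref{def:K}.

\begin{theorem}\label{th:main}
Let $n\geq2$, and let $(U_\e,V_\e)\in\cK_\e$ satisfy $\sup_\e\cG_\e(U_\e,V_\e)<\infty$ along a sequence $\e\to0$. Suppose that $u_\e\,dx$ converges weakly-$*$ to a measure $\mu$, as it always does along a subsequence. Then $v_\e\,dx$ and $|\nabla\chi_{U_\e}|$ also converge to $\mu$, and
\[
\mu\in\cV,\qquad \cW(\mu)\le\liminf_{\e\to0}\cG_\e(U_\e,V_\e).
\]
If the sets $U_\e$ stay in a bounded region, then $\mu(\R^n)=M$.
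\end{theorem}

Nothing is assumed about the topology of $U_\e$, the number of layers, or the regularity of the limit. The theorem is new for $n\ge3$. The matching upper bound is known for $n=2,3$~\cite{PR,LPR}, and we include a short proof for all $n$.

\begin{theorem}\label{th:upper}
Let $\Sigma\subset\R^n$ be a smooth closed embedded hypersurface with $2\Hn(\Sigma)=M$, and let $\mu=2\Hn\on\Sigma$. There exist $(U_\e,V_\e)\in\cK_\e$, lying within distance $O(\e)$ of $\Sigma$, such that $u_\e\,dx\to\mu$ and $\cG_\e(U_\e,V_\e)\to\cW(\mu)$.
\end{theorem}

Thus the $\Gamma$-limit of $\cG_\e$ exists at every such surface, and for $n=3$ it is~\eqref{eq:helfrich}. The compactness in Theorem~\ref{th:main} also identifies the optimal shape.

\begin{corol}\label{cor:sphere}
Let $\Omega\subset\R^3$ be a bounded open set containing a closed ball of surface area $M/2$. The infimum of $\cG_\e$ over pairs in $\cK_\e$ contained in $\Omega$ converges to $20\pi/3$. If such pairs satisfy $\cG_\e(U_\e,V_\e)\to20\pi/3$, then every weak-$*$ limit point of $u_\e\,dx$ is $2\mathcal H^2\on\Sigma$ for a round sphere $\Sigma$.
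\end{corol}

\subsection{Structure of this paper}

Section~\ref{sec:def} contains the definitions and the standard results that we use. In Section~\ref{sec:expansion} we expand the energy of layers swept out by straight rays, and prove Theorems~\ref{th:second} and~\ref{th:upper}. Section~\ref{sec:stability} extends the stability estimate to arbitrary configurations. In Section~\ref{sec:limit} we pass to the limit and prove Theorem~\ref{th:main} and Corollary~\ref{cor:sphere}. Section~\ref{sec:discussion} compares the results with earlier work and states what remains open. Two calculations are deferred to Appendices~\ref{app:ray} and~\ref{app:rays}.

\section{Definitions and conventions}\label{sec:def}

\subsection{Problem setting}

For bounded, compactly supported functions $f,g\geq0$ of equal mass, $d_1(f,g)$ is the minimum of $\int|X-Y|\,d\pi(X,Y)$ over measures $\pi$ with marginals $f\,dx$ and $g\,dx$. By Kantorovich duality~\cite[Theorem~5.10]{Villani}, it is also the maximum of $\int\varphi\,(f-g)$ over $1$-Lipschitz functions $\varphi$. An optimal $\pi$ and an optimal $\varphi$ satisfy
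\begin{equation}\label{eq:dual}
\varphi(X)-\varphi(Y)=|X-Y|\qquad\text{for $\pi$-a.e. }(X,Y).
\end{equation}

\begin{definition}\label{def:K}
$\cK_\e$ is the set of pairs $(U,V)$ of disjoint bounded measurable subsets of $\R^n$ with $|U|=|V|=\e M$ and $\Per(U)<\infty$.
\end{definition}

A dilation reduces $\cG_\e$ to $\cE$:
\begin{equation}\label{eq:scaling}
\cE(U/\e,V/\e)=\e^{3-n}\,\cG_\e(U,V).
\end{equation}
When $U$ is smooth we write $S=\partial U$, and $\nu$ for the \emph{inner} unit normal. We put $P=I-\nu\otimes\nu$, and $\nabla_S h=(\nabla h)P$ is the tangential derivative of a vector field $h$. Integrals over $S$, and the words `almost every' on $S$, refer to $\Hn$. Fourier coefficients are normalised so that $\int|f|^2=\sum_k|\hat f_k|^2$.

\subsection{Weak curvature}

The following is the definition of Hutchinson~\cite{Hutchinson}, written in terms of the normal.

\begin{definition}\label{def:V}
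Let $\mu=N\,\Hn\on\Sigma$ be a finite measure, where $\Sigma$ is countably $(n-1)$-rectifiable with approximate normals $\pm\nu(x)$, and $N$ takes values in the positive even integers. Let $\vf$ be the measure $\mu\otimes\frac12(\delta_{\nu(x)}+\delta_{-\nu(x)})$ on $\R^n\times\Sph$. Then $\mu\in\cV$ if there is a symmetric matrix field $A\in L^2(\vf)$ with $A(x,z)z=0$ such that
\begin{equation}\label{eq:weakA}
\int\bigl[(I-z\otimes z)\nabla_xg+A\nabla_zg-(\tr A)\,g\,z\bigr]\,d\vf(x,z)=0
\end{equation}
for all $g\in C^1_c(\R^n\times\R^n)$. In that case $\cW(\mu):=\int Q(A)\,d\vf$.
\end{definition}

The field $A$ is unique. To see this, subtract two solutions, take $g=g_1(x)g_2(z)$, and note that the values and gradients of $g_2$ at two antipodal points are arbitrary. By uniqueness $A$ is odd in $z$, so $Q(A)$ depends on $x$ only. On a smooth closed hypersurface $A$ is the shape operator. Taking $g$ independent of $z$ near the sphere shows that $\mu$ has generalised mean curvature vector $\vec H=-(\tr A)z$.

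\subsection{Extension and compactness theorems}

We use the area and coarea formulas and the following three results.
\begin{itemize}
\item \emph{Kirszbraun's theorem} \cite[2.10.43]{Federer}. A Lipschitz map from a subset of $\R^n$ to $\R^n$ extends to $\R^n$ with the same Lipschitz constant.
\item \emph{Whitney's theorem} \cite[Chapter~VI]{Stein}. Let $\varphi$ be a function and $\theta$ a Lipschitz vector field on a compact set, with $|\varphi(y)-\varphi(x)-\theta(x)\cdot(y-x)|\le C|y-x|^2$. Then $\varphi$ has an extension in $C^{1,1}(\R^n)$ whose gradient equals $\theta$ on that set.
\item \emph{The Federer--Fleming theorem} \cite[Theorem~27.3]{SimonGMT}. A sequence of integer rectifiable currents with bounded mass and bounded boundary mass has a subsequence that converges weakly to an integer rectifiable current.
\end{itemize}

\section{Geometrical expansion of the energy}\label{sec:expansion}

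\subsection{The energy of one ray}\label{sec:oneray}

Let $B$ be a symmetric matrix. On the interval where $I+tB$ is positive definite, put $J(t)=\det(I+tB)$, and let $\lambda$ be the inverse function of $t\mapsto\int_0^tJ$. Let $m>0$ and $0<w\le1$ be such that $\lambda$ is defined on $(-m/w,m/w)$. Define
\begin{align*}
c(m,w,B)&:=w\int_0^{m/w}\bigl(\lambda(r)-\lambda(-r)\bigr)\,dr,\\
e(m,w,B)&:=(m-1)^2+m^2\Bigl(\frac1w-1\Bigr)+\frac{m^4}{w^3}\,Q(B).
\end{align*}
The three terms of $e$ are nonnegative. They measure thickness, tilt, and bending.

\begin{lemma}\label{lem:ray}
We have $1+c(m,w,B)-2m\ge e(m,w,B)$. The difference of the two sides is $O(|B|^4)$ as $B\to0$, uniformly for $\frac12\le m\le2$ and $\frac12\le w\le1$.
\end{lemma}

For $n=2,3$ the inequality is due to~\cite{PR,LPR}. The proof is given in Appendix~\ref{app:ray}.

The quantity $c$ is a transport cost. Let $d$ be a smooth signed distance function near a piece of $S$, with $w=\nabla d\cdot\nu>0$, and let $B=D^2d(x)$. The map $(x,t)\mapsto x+t\nabla d(x)$ has Jacobian $wJ(t)$. Suppose that, up to null sets, $U$ is a disjoint union of segments $0<t<\ell(x)$ of such rays, and let $m(x)=w\int_0^{\ell}J$. Suppose that $V$ is the disjoint union of the adjacent segments on the side $t<0$ that carry the same mass $m(x)$. Then transport along the rays costs $\int_Sc(m,w,B)$, and $|U|=\int_Sm$. Hence
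\begin{equation}\label{eq:swept}
\cE(U,V)\le\int_S\bigl(1+c(m,w,B)-2m\bigr).
\end{equation}

\subsection{Second variation for a flat bilayer}

\begin{proof}[Proof of Theorem~\ref{th:second}]
Let $\tau_\pm$ be smooth periodic functions, to be chosen below. Let $d_\pm$ be the signed distance to the graph $x_n=\pm(1+\delta\tau_\pm(x'))$, positive on the side of $x_n=0$. For small $\delta$,
\[
d_\pm=1\mp x_n+\delta\tau_\pm+O(\delta^2)\qquad\text{in }C^2(\{|x_n|\le3\}).
\]
The function $\varphi=1+\min(d_+,d_-)$ is $1$-Lipschitz. Its ridge $\{d_+=d_-\}$ is a graph $x_n=\delta h+O(\delta^2)$, with $h=(\tau_+-\tau_-)/2$. Above the ridge we use the rays of $d_+$, and below it those of $d_-$. They sweep out $U_\delta$, and we define $V$ as in Section~\ref{sec:oneray}. On the two interfaces,
\begin{gather*}
\ell=1+\delta(p_\pm\mp h)+O(\delta^2),\qquad
\frac1w-1=\frac{\delta^2}2|\nabla(p_\pm-\tau_\pm)|^2+O(\delta^3),\\
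B=\delta D^2\tau_\pm+O(\delta^2),\qquad
m=1+\delta m_\pm+O(\delta^2),\qquad m_\pm:=p_\pm\mp h+\tfrac12\Delta\tau_\pm.
\end{gather*}
Since $\int|D^2\tau_\pm|^2=\int(\Delta\tau_\pm)^2$, Lemma~\ref{lem:ray} shows that the right-hand side of~\eqref{eq:swept} is $\delta^2$ times~\eqref{eq:squares}, up to $O(\delta^3)$.

We now choose $\tau_\pm$ so that this upper bound is sharp. On the interfaces $\varphi=1+\delta(\tau_\pm-p_\pm)+O(\delta^2)$, and the head segments have length $1+\delta(m_\pm+\frac12\Delta\tau_\pm)+O(\delta^2)$. Therefore $\varphi=O(\delta^2)$ on the outer boundary of $V$, provided that
\[
\tau_\pm-\Delta\tau_\pm=2p_\pm\mp h.
\]
Writing $\tau_\pm=a\pm h$, we solve this mode by mode:
\[
\hat a_k=\frac{2\hat q_k}{1+|k|^2},\qquad \hat h_k=\frac{2\hat b_k}{2+|k|^2},\qquad\text{whence}\quad (\widehat{m_\pm})_k=\frac{\hat q_k}{1+|k|^2}.
\]
With this choice, $V$ differs from $\{\varphi>0\}\setminus U_\delta$ by a set of measure $O(\delta^2)$ on which $\varphi=O(\delta^2)$. For every competitor $V'$, duality gives
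\[
d_1(\chi_{U_\delta},\chi_{V'})\ge\int_{U_\delta}\varphi-\int_{\{\varphi>0\}\setminus U_\delta}\varphi
=\int_{U_\delta}\varphi-\int_V\varphi-O(\delta^4).
\]
The difference of the last two integrals is the cost of the transport along the rays. So~\eqref{eq:swept} gives the infimum up to $O(\delta^4)$.

Finally, with $\kappa=|k|^2$, the contribution of mode $k$ to~\eqref{eq:squares} is
\[
\frac{\kappa^3+2\kappa^2}{(2+\kappa)^2}\,|\hat b_k|^2+\frac{2+\kappa(\kappa-1)^2+2\kappa^2}{(1+\kappa)^2}\,|\hat q_k|^2
=\frac{\kappa^2}{2+\kappa}\,|\hat b_k|^2+\frac{2-\kappa+\kappa^2}{1+\kappa}\,|\hat q_k|^2.\qedhere
\]
\end{proof}

\subsection{Energy of a curved bilayer}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $A$ be the shape operator of $\Sigma$, and let $J_\Sigma(t)=\det(I+\e tA)$. Let $U$ be the $r$-neighbourhood of $\Sigma/\e$. Since $\int_{-r}^rJ_\Sigma=2r+O(\e^2)$ for bounded $r$, we can choose $r=1+O(\e^2)$ so that $|U|=\e^{1-n}M$.

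Use the normals of $\Sigma/\e$ as rays. Divide each normal segment of $U$ into two parts, in such a way that both of its ends receive the same mass per unit area of $\partial U$. This mass is
\[
m=\frac{\int_{-r}^rJ_\Sigma}{J_\Sigma(r)+J_\Sigma(-r)}=1+O(\e^2).
\]
Moreover $w=1$ and $B=\pm\e A+O(\e^2)$. Define $V$ as in Section~\ref{sec:oneray}. By~\eqref{eq:swept} and Lemma~\ref{lem:ray},
\[
\cE(U,V)\le\e^{3-n}\Bigl(2\int_\Sigma Q(A)+O(\e)\Bigr).
\]
For $(U_\e,V_\e)=(\e U,\e V)$ we have $u_\e\,dx\to\mu$, and $\limsup\cG_\e\le\cW(\mu)$ by~\eqref{eq:scaling}. The opposite inequality follows from Theorem~\ref{th:main}, whose proof does not use the present theorem.
\end{proof}

\section{Stability under arbitrary deformations}\label{sec:stability}

In this section $U$ is any bounded open set with smooth boundary $S$, and $V$ is a bounded set disjoint from $U$ with $|V|=|U|$. We fix $\pi$ and $\varphi$ as in~\eqref{eq:dual} for the pair $(\chi_U,\chi_V)$.

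\subsection{Preliminary definitions and results}

For $\sigma>0$ define the closed set
\[
T_\sigma:=\{x\in\R^n:\ \varphi(x\pm\sigma\theta)=\varphi(x)\pm\sigma\ \text{ for some }\theta\in\Sph\},
\qquad T:=\bigcup_{\sigma>0}T_\sigma.
\]
The next lemma collects known properties of transport rays~\cite{EG,CFM,LPR} in the form that we need. It is proved in Appendix~\ref{app:rays}.

\begin{lemma}\label{lem:rays}
For $x\in T$ the vector $\theta=\theta(x)$ is unique and equals $\nabla\varphi(x)$. On $T_\sigma$ it is Lipschitz with constant $3/\sigma$.

Let $-\beta(x)<0<\alpha(x)$ be the endpoints of the maximal interval on which $\varphi(x+t\theta(x))=\varphi(x)+t$. For $x\in S\cap T$ put $w=\theta\cdot\nu$ and $\Psi(x,t)=x+t\theta(x)$. For almost every $x\in S\cap T$ the following holds.
\begin{enumerate}
\item If $w=0$, then the Jacobian of $\Psi$ at $(x,t)$ vanishes for all $t$.
\item If $w\ne0$, then there is a symmetric matrix $B(x)$ with $B\theta=0$, whose restriction to the tangent space of $S$ is the approximate differential of $\theta|_{S\cap T}$. For $-\beta<t<\alpha$ the matrix $I+tB$ is positive definite, and the Jacobian of $\Psi$ is $|w|J(t)$.
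\end{enumerate}
\end{lemma}

We now obtain~\eqref{eq:swept} in the opposite direction. For $n=3$ this is essentially the estimate of~\cite{LPR}. We record in addition the bound~\eqref{eq:lengths}, which forces the rays to be long. Where $m=0$ we set $e:=1$.

\begin{lemma}\label{lem:lower}
There is a measurable function $m:S\to[0,\infty)$, vanishing outside $\{x\in S\cap T: w>0\}$, such that
\begin{gather}
\cE(U,V)\ge\int_Se(m,w,B),\label{eq:lower}\\
m\le\min\Bigl\{\int_0^\alpha J(t)\,dt,\ \int_0^\beta J(-t)\,dt\Bigr\}\qquad\text{a.e. on }\{m>0\},\label{eq:lengths}\\
\Bigl|\int_Uf-\int_Sfm\Bigr|+\Bigl|\int_Vf-\int_Sfm\Bigr|\le\Lip(f)\,d_1(\chi_U,\chi_V)\quad\text{for all Lipschitz }f.\label{eq:close}
\end{gather}
\end{lemma}

\begin{proof}
For $x\in S\cap T$ let
\[
\ell(x):=\sup\{t\in[0,\alpha(x)]:\ \Psi(x,t')\in U\text{ for all }0<t'<t\}.
\]
This is a Borel function, and $w\ge0$ where $\ell>0$. The map $\Psi$ is injective on $\{0<t<\ell(x)\}$. Indeed, if $X=\Psi(x,t)$ with $0<t<\ell(x)$, then $X\in T$, and $x$ is the first point of $S$ on the half-line from $X$ in the direction $-\theta(X)$. Also, $\Psi$ is locally Lipschitz on each set $(S\cap T_\sigma)\times\R$. Hence the area formula applies, and $\Psi$ maps null sets to null sets.

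For $\pi$-almost every $(X,Y)$ we have $X\in U$, $Y\notin\overline U$, and~\eqref{eq:dual}. Let $x$ be the first point of $S$ on the segment from $X$ to $Y$. It is an interior point of this segment, so $x\in T$ and
\[
X=\Psi(x,t),\qquad Y=\Psi(x,-s),\qquad 0<t\le\ell(x),\quad 0<s\le\beta(x),\quad |X-Y|=t+s.
\]
The image under $\Psi$ of the graph $\{t=\ell(x)\}$ is a null set. It follows that $\Psi$ parametrises almost all of $U$, and that under $\pi$ the pair $(x,t)$ has density $wJ(t)$ on $\{0<t<\ell(x)\}$. Put $m=w\int_0^\ell J$ where $w,\ell>0$, and $m=0$ elsewhere. Then $x$ has density $m$ under $\pi$. In particular $|U|=\int_Sm$. Estimate~\eqref{eq:close} follows from $|X-x|+|Y-x|=|X-Y|$.

Let $Z$ be a Borel subset of $\{\ell(x)>0,\ 0<s\le\beta(x)\}$. The second marginal of $\pi$ is at most Lebesgue measure, so
\[
\pi\bigl((x,s)\in Z\bigr)\le\bigl|\{\Psi(x,-s):(x,s)\in Z\}\bigr|\le\int_ZwJ(-s)\,ds\,d\Hn(x).
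\]
Thus $(x,s)$ has a density $\rho$ with $0\le\rho(x,s)\le wJ(-s)$ and $\int_0^\beta\rho(x,s)\,ds=m(x)$. Together with the definition of $m$, and $w\leq1$, this proves~\eqref{eq:lengths}. It also shows that $\lambda$ is defined on $(-m/w,m/w)$.

Among all densities with these two properties, the first moment is least for the one that equals $wJ(-s)$ on an initial interval. Therefore, where $m>0$,
\[
\int_0^\beta s\rho\,ds\ge-w\int_0^{m/w}\lambda(-r)\,dr,\qquad
\int_0^\ell t\,wJ(t)\,dt=w\int_0^{m/w}\lambda(r)\,dr.
\]
Adding and integrating gives $d_1(\chi_U,\chi_V)\ge\int_{\{m>0\}}c(m,w,B)$. Now~\eqref{eq:lower} follows from Lemma~\ref{lem:ray}.
\end{proof}

\subsection{A director on the whole interface}

The field $\theta$ need not be defined on all of $S$, and it may jump. We keep it only on long rays and interpolate elsewhere. The interpolation has a cost proportional to the discarded area, and the energy bounds that area.

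\begin{prop}\label{prop:director}
Let $(U,V)\in\cK_\e$, with $U$ open and smooth, and write $G=\cG_\e(U,V)$. There exist a function $m\geq0$ on $S$, a Lipschitz map $\Theta:\R^n\to\R^n$ with $|\Theta|\le1$, and a field $\tilde B$ of symmetric matrices on $S$, such that
\begin{gather}
\int_S\Bigl(\frac{(m-1)^2}{\e^2}+\frac{|\Theta-\nu|^2}{\e^2}+|\nabla_S\Theta|^2\Bigr)\le CG,\label{eq:dir1}\\
\int_SQ(\tilde B)\le G,\qquad \int_S|\tilde B-\nabla_S\Theta|\le C\e G,\label{eq:dir2}\\
\Bigl|\int fu-\int_Sfm\Bigr|+\Bigl|\int fv-\int_Sfm\Bigr|\le\e\Lip(f)\,\cF_\e(U,V)\quad\text{for all Lipschitz }f.\label{eq:dir3}
\end{gather}
The constant $C$ depends only on $n$.
\end{prop}

\begin{proof}
By~\eqref{eq:scaling} it suffices to treat $\e=1$, with $G=\cE(U,V)$. Take $m$ from Lemma~\ref{lem:lower}, so that~\eqref{eq:dir3} follows from~\eqref{eq:close}. Define
\[
S_g:=\{x\in S:\ m\ge\tfrac12,\ |B|\le1\}.
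\]
Where $m<\frac12$ we have $e\geq\frac14$, and where $m\ge\frac12$ we have $e\ge|B|^2/192$. Hence
\begin{equation}\label{eq:bad}
\Hn(S\setminus S_g)\le192\,G.
\end{equation}

On $S_g$ we have $J(t)\le2^{n-1}$ for $|t|\le1$. By~\eqref{eq:lengths}, both $\alpha$ and $\beta$ are then at least $\sigma:=2^{-n}$. So $S_g\subset T_\sigma$ up to a null set. Extend $\theta|_{T_\sigma}$ to $\R^n$ by Kirszbraun's theorem, and compose with the projection onto the closed unit ball. The resulting map $\Theta$ has Lipschitz constant at most $3\cdot2^n$. Almost everywhere on $S_g$,
\[
\Theta=\theta,\qquad \nabla_S\Theta=BP,\qquad |\Theta-\nu|^2=2(1-w)\le8e,\qquad |\nabla_S\Theta|^2\le|B|^2\le192e.
\]
On $S\setminus S_g$, both $|\Theta-\nu|$ and $|\nabla_S\Theta|$ are bounded by a dimensional constant. Thus~\eqref{eq:lower} and~\eqref{eq:bad} give~\eqref{eq:dir1}.

Set $\tilde B=\min(m,1)^2B$ on $S_g$, and $\tilde B=0$ elsewhere. Then $Q(\tilde B)\le e$, which gives the first bound in~\eqref{eq:dir2}. Since $B\theta=0$, we have $B-BP=B(\nu-\theta)\otimes\nu$. Therefore on $S_g$
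\[
|\tilde B-\nabla_S\Theta|\le2|m-1||B|+|B||\nu-\theta|\le Ce.
\]
On $S\setminus S_g$ we use~\eqref{eq:bad} again.
\end{proof}

\begin{remark}
The exceptional set $S\setminus S_g$ contributes to~\eqref{eq:dir1} at the same order as bending, with a constant that is not sharp. This does not affect the limit energy, because the contribution of that set to the $L^1$-norm in~\eqref{eq:dir2} vanishes as $\e\to0$.
\end{remark}

\section{The limit of vanishing thickness}\label{sec:limit}

\subsection{Integer multiplicity}

In the next two lemmas, $U_j$ are smooth bounded open sets with boundaries $S_j$, and $\Theta_j$ are Lipschitz maps with $|\Theta_j|\le1$. We assume that
\begin{equation}\label{eq:hyp}
|U_j|\to0,\qquad\int_{S_j}|\Theta_j-\nu_j|^2\to0,\qquad\sup_j\int_{S_j}\bigl(1+|\nabla_{S_j}\Theta_j|^2\bigr)<\infty.
\end{equation}
Let $\vf_j$ be the image of $\Hn\on S_j$ under $x\mapsto(x,\nu_j(x))$. After passing to a subsequence, $\vf_j$ converges weakly-$*$ to a measure $\vf$. We disintegrate it as $\vf=\mu\otimes\vf_x$, where $\vf_x$ are probability measures on $\Sph$.

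\begin{lemma}\label{lem:integer}
We have $\mu=N\,\Hn\on\Sigma$, where $\Sigma$ is countably rectifiable and $N$ is even. Moreover $\vf_x=\frac12(\delta_{\nu(x)}+\delta_{-\nu(x)})$ for $\mu$-almost every $x$, where $\pm\nu(x)$ are the normals of $\Sigma$.
\end{lemma}

\begin{proof}
We cut $S_j$ into pieces on which the orientations cannot cancel. Fix $\omega\in\Sph$. For $0<a<1$, consider the integer rectifiable current
\[
R_j:=[S_j]\on\{\Theta_j\cdot\omega>a\},
\]
which we identify with the vector measure $\nu_j\,\Hn\on(S_j\cap\{\Theta_j\cdot\omega>a\})$. By the coarea formula on the closed manifold $S_j$, the mass of its boundary satisfies
\[
\int_0^1\mathbf M(\partial R_j)\,da\le\int_{S_j}|\nabla_{S_j}\Theta_j|\le C.
\]
By Fatou's lemma, $\liminf_j\mathbf M(\partial R_j)<\infty$ for almost every $a$. For all but countably many $a$ we also have $\vf(\{z\cdot\omega=a\})=0$. Call the cap $\Gamma=\{z\in\Sph:z\cdot\omega>a\}$ \emph{good} if both properties hold. Fix a countable family of good caps that is a base for the topology of $\Sph$.

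Let $\Gamma$ be one of these caps. Since $\Theta_j-\nu_j\to0$ in $L^2$ and $\vf$ does not charge the boundary of the cap, $R_j$ converges to
\begin{equation}\label{eq:RC}
R_\Gamma:=\Bigl(\int_\Gamma z\,d\vf_x(z)\Bigr)\mu.
\end{equation}
The Federer--Fleming theorem, applied along a subsequence with bounded boundary mass, shows that $R_\Gamma$ is integer rectifiable. Since $z\cdot\omega>a$ on $\Gamma$, we have $a\,\vf_x(\Gamma)\,\mu\le|R_\Gamma|$. Finitely many caps cover the sphere, so $\mu=N\,\Hn\on\Sigma$ with $\Sigma$ countably rectifiable and $N>0$.

The approximate normals of two rectifiable sets agree up to sign almost everywhere on their intersection. Hence~\eqref{eq:RC} gives, for almost every $x\in\Sigma$ and every cap of the family,
\begin{equation}\label{eq:quant}
N(x)\int_\Gamma z\,d\vf_x(z)\in\Z\,\nu(x).
\end{equation}
Suppose that the support of $\vf_x$ contained a point $z_0\ne\pm\nu(x)$. Choose a cap of the family that contains $z_0$ and contains neither of $\pm\nu(x)$. The integral in~\eqref{eq:quant} is then a nonzero vector in the convex cone generated by this cap, which is impossible. Thus
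\[
N(x)\vf_x=N_+(x)\delta_{\nu(x)}+N_-(x)\delta_{-\nu(x)}.
\]
No cap contains two antipodal points, so~\eqref{eq:quant} shows that $N_\pm$ are integers.

Finally, $\int_{S_j}f\nu_j=-\int_{U_j}\nabla f\to0$ for every $f\in C_c^1(\R^n)$. Hence $\int z\,d\vf_x=0$ for $\mu$-almost every $x$, that is, $N_+=N_-$.
\end{proof}

\subsection{The second fundamental form}

\begin{lemma}\label{lem:curv}
Assume in addition that $\tilde B_j$ are symmetric matrix fields on $S_j$ with
\[
\sup_j\int_{S_j}Q(\tilde B_j)<\infty,\qquad\int_{S_j}|\tilde B_j-\nabla_{S_j}\Theta_j|\to0.
\]
Then $\mu\in\cV$ and $\cW(\mu)\le\liminf_j\int_{S_j}Q(\tilde B_j)$.
\end{lemma}

\begin{proof}
Pass to a subsequence that realises the lower limit, and write $D_j=\nabla_{S_j}\Theta_j$. The form $Q$ is positive definite. By the Cauchy--Schwarz inequality and the Riesz representation theorem, after a further extraction there is a symmetric $A\in L^2(\vf)$ such that
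\begin{equation}\label{eq:pair}
\lim_j\int_{S_j}f(x,\nu_j)D_j=\lim_j\int_{S_j}f(x,\nu_j)\tilde B_j=\int fA\,d\vf
\qquad\text{for all }f\in C_c(\R^n\times\Sph).
\end{equation}
Since $D_j\nu_j=0$, we have $Az=0$. For a continuous, compactly supported symmetric field $Z(x,z)$ we have $Q(\tilde B_j)\ge2Q(\tilde B_j,Z)-Q(Z)$, where $Q(\cdot,\cdot)$ is the associated bilinear form. Integrate, let $j\to\infty$, and let $Z\to A$ in $L^2(\vf)$. This gives
\[
\int Q(A)\,d\vf\le\lim_j\int_{S_j}Q(\tilde B_j).
\]

It remains to verify~\eqref{eq:weakA}. Every Lipschitz vector field $h$ on $S=S_j$ satisfies
\begin{equation}\label{eq:stokes}
\int_S\bigl[(\nabla_Sh)^T\nu-(\dv_Sh)\,\nu\bigr]=0.
\end{equation}
Indeed, for $h$ smooth on $\R^n$ the integrand equals $(\nabla h)^T\nu-(\dv h)\nu$, and its integral vanishes by the divergence theorem. The general case follows by approximation. Note that~\eqref{eq:stokes} contains no derivative of $\nu$.

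Take $h=g(x,\Theta_j)\Theta_j$. The tangential gradient of $g(x,\Theta_j(x))$ is $\gamma_j=P_j\nabla_xg+D_j^T\nabla_zg$, and~\eqref{eq:stokes} becomes
\[
\int_{S_j}\Bigl[g\,D_j^T\nu_j+(\Theta_j\cdot\nu_j)\gamma_j-\bigl(g\tr D_j+\Theta_j\cdot\gamma_j\bigr)\nu_j\Bigr]=0.
\]
Here $g$ and its derivatives are evaluated at $(x,\Theta_j)$. By~\eqref{eq:hyp} and the Cauchy--Schwarz inequality, replacing $\Theta_j$ by $\nu_j$ wherever it is not differentiated changes the integral by $o(1)$. After this replacement the last term vanishes, because $\gamma_j$ is tangential. Using~\eqref{eq:pair}, $A^T=A$, and $Az=0$, we obtain~\eqref{eq:weakA}. Together with Lemma~\ref{lem:integer} this shows that $\mu\in\cV$.
\end{proof}

\subsection{Compactness and lower bound}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first reduce to smooth sets. Fix $\e$ and $(U,V)\in\cK_\e$. There are uniformly bounded smooth open sets $U^i$ with $\chi_{U^i}\to\chi_U$ in $L^1$ and $\Per(U^i)\to\Per(U)$~\cite[Theorem~3.42]{AFP}. After dilations by factors tending to $1$, we may assume that $|U^i|=|U|$. Let $V^i$ be the union of $V\setminus U^i$ and a ball of volume $|V\cap U^i|\to0$, with a fixed centre far from all these sets. Then $(U^i,V^i)\in\cK_\e$ and $\chi_{V^i}\to\chi_V$ in $L^1$.

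The supports are uniformly bounded, so the distances $d_1$ converge, and $\cG_\e(U^i,V^i)\to\cG_\e(U,V)$. Convergence of the perimeters also gives $|\nabla\ch\nobreak i_{}|$-independent weak-$*$ convergence of the perimeter measures of $U^i$ to that of $U$. By a diagonal argument we may therefore assume that every $U_\e$ is smooth.

Apply Proposition~\ref{prop:director}. The areas $\Hn(S_\e)\le\cF_\e(U_\e,V_\e)=2M+\e^2\cG_\e(U_\e,V_\e)$ are bounded, so~\eqref{eq:dir1} gives $\int_{S_\e}|m_\e-1|\to0$. By~\eqref{eq:dir3}, the measures $u_\e\,dx$, $v_\e\,dx$, and $\Hn\on S_\e$ all converge to $\mu$.

Take a subsequence that realises $\liminf\cG_\e$. Since $|U_\e|=\e M$, estimate~\eqref{eq:dir1} gives~\eqref{eq:hyp}, and~\eqref{eq:dir2} gives the hypotheses of Lemma~\ref{lem:curv}. That lemma yields $\mu\in\cV$ and $\cW(\mu)\le\liminf\cG_\e$. The last statement of the theorem holds because $\int u_\e=M$.
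\end{proof}

\subsection{Optimal vesicles}

We use Simon's monotonicity identity~\cite{Simon93}, \cite[Appendix~A]{KS}. It states that a compactly supported integral $2$-varifold $\mu$ in $\R^3$ with $\vec H\in L^2(\mu)$ satisfies
\begin{equation}\label{eq:mono}
\pi N(x_0)+\int\Bigl|\frac14\vec H(x)+\frac{(x-x_0)^\perp}{|x-x_0|^2}\Bigr|^2d\mu(x)=\frac1{16}\int|\vec H|^2\,d\mu.
\end{equation}
Here $N(x_0)$ is the density at $x_0$, and $\perp$ denotes the component normal to the varifold at $x$.

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
For a round sphere,~\eqref{eq:helfrich} equals $20\pi/3$. By Theorem~\ref{th:upper}, the upper limit of the infima is at most this number.

By Theorem~\ref{th:main}, any limit $\mu$ of a sequence in $\Omega$ with bounded energy belongs to $\cV$, has compact support, and has mass $M$. Since $Az=0$, we have $|A|^2\ge\frac12(\tr A)^2$, so $Q(A)\ge\frac5{24}|\vec H|^2$. Since $N\ge2$ almost everywhere,~\eqref{eq:mono} gives
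\[
\cW(\mu)\geq\frac5{24}\int|\vec H|^2\,d\mu\ge\frac5{24}\cdot32\pi=\frac{20\pi}3.
\]
This proves the convergence of the infima.

If equality holds, then $N=2$ almost everywhere, and
\[
\vec H(x)=-4\,\frac{(x-x_0)^\perp}{|x-x_0|^2}\qquad\text{for $\mu\otimes\mu$-a.e. }(x,x_0).
\]
Fix $x$ with $\vec H(x)\neq0$ such that this holds for $\mu$-almost every $x_0$. The equation says that $x_0$ lies on a sphere $\Sigma$ through $x$, of radius $R=2/|\vec H(x)|$. So $\mu$ is carried by $\Sigma$, and the same equation gives $|\vec H|=2/R$ almost everywhere. From $\int|\vec H|^2d\mu=32\pi$ we obtain $\mu(\R^3)=8\pi R^2$. Since $N=2$, it follows that $\mu=2\mathcal H^2\on\Sigma$.
\end{proof}

\section{Discussion and conclusions}\label{sec:discussion}

\subsection{Comparing the linear and the nonlinear estimate}

The three terms of $e$ in~\eqref{eq:lower} are the three squares in~\eqref{eq:squares}, and $\Theta$ plays the role of the normal of the auxiliary surfaces $\tau_\pm$. The Fourier calculation explains why the proof of Theorem~\ref{th:main} never differentiates the true normal: by Theorem~\ref{th:second}, short ripples of the interface cost only their slope. The curvature of the limit is the weak limit of $\nabla_S\Theta$.

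\subsection{Comparison with~\cite{LPR} and~\cite{LR}}

The parametrisation by transport rays and the ray-wise inequality come from~\cite{PR,LPR}. The use of currents built from a director, together with curvature varifolds, appears in~\cite{LR}, which builds on the generalised Gauss graphs of~\cite{AST}. Two steps are new here. Proposition~\ref{prop:director} produces a global Lipschitz director from the energy bound alone. Lemma~\ref{lem:integer} replaces the Gauss graph by a decomposition into caps. This requires only an $L^1$-bound on $\nabla_S\Theta$, and so works in every dimension and for any number of collapsing sheets.

\subsection{Generalisations and extensions}

We have not constructed recovery sequences for all of $\cV$. A diagonal argument extends Theorem~\ref{th:upper} to every $\mu$ that is a limit of smooth embedded hypersurfaces of the given area, with convergence of $\cW$. At other singular varifolds we have only the lower bound, and we do not claim that it is sharp.

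The compactness result extends to other transport costs. For $\gamma>1$, replace $\e^{-1}d_1(u,v)$ by the minimum of $\gamma^{-1}\int(|X-Y|/\e)^\gamma\,d\pi$, and replace $2M$ by $(1+1/\gamma)M$. Since $t^\gamma/\gamma\ge t-1+1/\gamma$, the new excess energy is at least $\cG_\e$, so Theorem~\ref{th:main} applies to it. We expect the sharp bending modulus to be larger in that case.

For the $H^{-1}$-model of~\cite{vGP}, with only the boundary of $U$ penalised, a curvature limit is conjectured in~\cite{DSX}. Lemmas~\ref{lem:integer} and~\ref{lem:curv} do not depend on the model. Proposition~\ref{prop:director} does, because it uses the straightness of the transport rays.

\appendix

\section{Proof of Lemma~\ref{lem:ray}}\label{app:ray}

Let $\kappa_i$ be the eigenvalues of $B$. Put $a_i=\kappa_i/(1+t\kappa_i)$ and $s_j=\sum_ia_i^j$. Then $J'=s_1J$ and $s_j'=-js_{j+1}$. Starting from $\lambda'=1/J$ and evaluating at $t=\lambda(r)$, we find
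\begin{align*}
\lambda''&=-J^{-2}s_1,\\
\lambda'''&=J^{-3}(2s_1^2+s_2),\\
\lambda^{(4)}&=-J^{-4}(6s_1^3+7s_1s_2+2s_3),\\
\lambda^{(5)}&=J^{-5}\bigl(24s_1^4+46s_1^2s_2+22s_1s_3+7s_2^2+6s_4\bigr).
\end{align*}
The fifth derivative is nonnegative, because
\[
46s_1^2s_2+22s_1s_3+6s_4=\sum_ia_i^2\bigl(46s_1^2+22s_1a_i+6a_i^2\bigr)
\]
and $22^2<4\cdot46\cdot6$. Also $\lambda'(0)=1$ and $\lambda'''(0)=12Q(B)$. Taylor's theorem for the odd function $\lambda(r)-\lambda(-r)$ gives
\[
\lambda(r)-\lambda(-r)\ge2r+4Q(B)r^3\qquad\text{for }0\leq r<m/w.
\]
Integration yields $c\ge m^2/w+m^4Q(B)/w^3$, which is the stated inequality. For bounded $r$ and small $B$ we have $\lambda^{(5)}=O(|B|^4)$, and this bounds the remainder.

\section{Proof of Lemma~\ref{lem:rays}}\label{app:rays}

Let $x\in T_\sigma$, with direction $\theta$, and let $\xi\in\R^n$. Then
\[
\varphi(x+\xi)\le\varphi(x-\sigma\theta)+|\xi+\sigma\theta|\le\varphi(x)+\theta\cdot\xi+\frac{|\xi|^2}{2\sigma}.
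\]
Comparison with $x+\sigma\theta$ gives the corresponding lower bound, so
\begin{equation}\label{eq:taylor}
|\varphi(x+\xi)-\varphi(x)-\theta\cdot\xi|\le\frac{|\xi|^2}{2\sigma}.
\end{equation}
Hence $\theta=\nabla\varphi(x)$. For $x,y\in T_\sigma$, use~\eqref{eq:taylor} to expand $\varphi(x+\xi)$ at $x$ and at $y$, and to expand $\varphi(x)$ at $y$. This gives
\[
|(\theta(x)-\theta(y))\cdot\xi|\le\frac{|\xi|^2+|x+\xi-y|^2+|x-y|^2}{2\sigma}.
\]
Taking $\xi$ parallel to $\theta(x)-\theta(y)$, with $|\xi|=|x-y|$, gives the Lipschitz constant $3/\sigma$.

Fix a closed ball containing the $1$-neighbourhood of $S$. For $\sigma=2^{-j}$, $j\geq1$, Whitney's theorem gives $\varphi_\sigma\in C^{1,1}(\R^n)$ with $\varphi_\sigma=\varphi$ and $\nabla\varphi_\sigma=\theta$ on the part of $T_\sigma$ in this ball. For almost every $x\in S\cap T$ there is such a $\sigma$ with the following three properties: $x\in T_{2\sigma}$; $x$ is a density point of $S\cap T_\sigma$ in $S$; and $\nabla\varphi_\sigma|_S$ is differentiable at $x$. Call its differential $D$. It is the approximate differential of $\theta|_{S\cap T}$.

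Since $|\theta|=1$, we have $\theta\cdot D\zeta=0$ for every tangent vector $\zeta$. Moreover $\zeta'\cdot D\zeta$ is symmetric in the tangent vectors $\zeta,\zeta'$. Indeed, it differs from the intrinsic Hessian of $\varphi_\sigma|_S$ by a multiple of the second fundamental form of $S$.

Suppose that $w=0$, so that $\theta$ is tangent to $S$ at $x$. The points $x+t\theta$ with $|t|\le\sigma$ lie in $T_\sigma$, and $\nabla\varphi_\sigma=\theta$ at these points. A smooth curve in $S$ through $x$ with velocity $\theta$ stays within $O(t^2)$ of them. Since $\nabla\varphi_\sigma$ is Lipschitz, it follows that $D\theta=0$. The differential of $\Psi$ then maps both $(\theta,0)$ and $(0,1)$ to $\theta$, so it is singular.

Suppose that $w\ne0$. Define $B$ by $B\theta=0$ and $B\zeta=D\zeta$ for tangent $\zeta$. By the two properties of $D$ above, $B$ is symmetric. The differential of $\Psi$ is
\[
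(\zeta,s)\mapsto(I+tB)(\zeta+s\theta),
\]
so its Jacobian is $|w|\,|\det(I+tB)|$.

It remains to prove that $I+tB$ is positive definite. Integrating $\nabla\varphi_\sigma$ along curves in $S$ gives
\[
\varphi(x+\xi)=\varphi(x)+\theta\cdot\xi+\tfrac12\,\xi\cdot B\xi+o(|\xi|^2)\qquad\text{for }x+\xi\in S\cap T_\sigma.
\]
On the other hand, for $0<r<\beta(x)$,
\[
\varphi(x+\xi)\le\varphi(x)-r+|\xi+r\theta|=\varphi(x)+\theta\cdot\xi+\frac{|\xi|^2-(\theta\cdot\xi)^2}{2r}+O(|\xi|^3).
\]
Because $x$ is a density point, we conclude that $\zeta\cdot B\zeta\le(|\zeta|^2-(\theta\cdot\zeta)^2)/r$ for all tangent $\zeta$. Both sides are unchanged when a multiple of $\theta$ is added to $\zeta$, so $B\le I/r$. In the same way $B\ge-I/r$ for $0<r<\alpha(x)$. Hence $I+tB$ is positive definite for $-\beta<t<\alpha$.

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

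\bibitem{AST} G.~Anzellotti, R.~Serapioni, and I.~Tamanini, Curvatures, functionals, currents, \emph{Indiana Univ. Math. J.} 39 (1990), 617--669.

\bibitem{BlomPeletier} J.~G. Blom and M.~A. Peletier, A continuum model of lipid bilayers, \emph{European J. Appl. Math.} 15 (2004), 487--508.

\bibitem{CFM} L.~A. Caffarelli, M.~Feldman, and R.~J. McCann, Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs, \emph{J. Amer. Math. Soc.} 15 (2002), 1--26.

\bibitem{CG} J.~Candau-Tilh and M.~Goldman, Existence and stability results for an isoperimetric problem with a non-local interaction of Wasserstein type, \emph{ESAIM Control Optim. Calc. Var.} 28 (2022).

\bibitem{Canham} P.~B. Canham, The minimum energy of bending as a possible explanation of the biconcave shape of the human red blood cell, \emph{J. Theoret. Biol.} 26 (1970), 61--81.

\bibitem{DSX} Q.~Du, J.~M. Scott, and Z.~Xu, Ohta--Kawasaki energy for amphiphiles: asymptotics and phase-field simulations, arXiv:2401.05679.

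\bibitem{EG} L.~C. Evans and W.~Gangbo, Differential equations methods for the Monge--Kantorovich mass transfer problem, \emph{Mem. Amer. Math. Soc.} 137 (1999), no.~653.

\bibitem{Federer} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{vGP} Y.~van Gennip and M.~A. Peletier, Stability of monolayers and bilayers in a copolymer-homopolymer blend model, arXiv:0710.3298.

\bibitem{Helfrich} W.~Helfrich, Elastic properties of lipid bilayers: theory and possible experiments, \emph{Z. Naturforsch. C} 28 (1973), 693--703.

\bibitem{Hutchinson} J.~E. Hutchinson, Second fundamental form for varifolds and the existence of surfaces minimising curvature, \emph{Indiana Univ. Math. J.} 35 (1986), 45--71.

\bibitem{KS} E.~Kuwert and R.~Sch\"atzle, Removability of point singularities of Willmore surfaces, \emph{Ann. of Math.} 160 (2004), 315--357.

\bibitem{LPR} L.~Lussardi, M.~A. Peletier, and M.~R\"oger, Variational analysis of a mesoscale model for bilayer membranes, \emph{J. Fixed Point Theory Appl.} 15 (2014), 217--240.

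\bibitem{LR} L.~Lussardi and M.~R\"oger, Gamma convergence of a family of surface--director bending energies with small tilt, \emph{Arch. Ration. Mech. Anal.} 219 (2016), 985--1016.

\bibitem{NTV} M.~Novack, I.~Topaloglu, and R.~Venkatraman, Least Wasserstein distance between disjoint shapes with perimeter regularization, \emph{J. Funct. Anal.} 284 (2023).

\bibitem{PR} M.~A. Peletier and M.~R\"oger, Partial localization, lipid bilayers, and the elastica functional, \emph{Arch. Ration. Mech. Anal.} 193 (2009), 475--537.

\bibitem{SimonGMT} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{Simon93} L.~Simon, Existence of surfaces minimizing the Willmore functional, \emph{Comm. Anal. Geom.} 1 (1993), 281--326.

\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

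\bibitem{Villani} C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}

\end{document}
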